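# Rectifiability of cut-and-project sets with Liouville slopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burago and Kleiner asked whether the separated nets produced by the cut-and-project method are bi-Lipschitz equivalent to a lattice. This is known for Diophantine slopes. We show that for windows with smooth boundary the answer is decided by the codimension. First, in every dimension $d\ge2$ and codimension $k\ge2$ we construct a window, bounded by a $C^\infty$ sphere, whose net is not equivalent to $\mathbb Z^d$ for a residual set of slopes. Second, we prove that in codimension one the net is equivalent to $\mathbb Z^d$ for every slope.

## 1. Introduction

This paper concerns the large-scale geometry of the point sets used to model quasicrystals. A subset of $\mathbb R^d$ is a *separated net* if its points are uniformly separated and it meets every ball of some fixed radius. It is *rectifiable* if it admits a bi-Lipschitz bijection onto $\mathbb Z^d$.

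Answering a question of Furstenberg and Gromov, Burago and Kleiner [BK1] and McMullen [M] found non-rectifiable nets. Cortez and Navas [CN] later found repetitive ones. On the other hand, the nets of primitive substitution tilings [S] and all linearly repetitive nets [ACG] are rectifiable. For the other main source of aperiodic order, the cut-and-project method, only partial results are available.

The construction starts from the following data, with $d\ge2$ throughout.

- **(Slope)** A real $k\times d$ matrix $\alpha$, with graph $E_\alpha=\{(x,\alpha x):x\in\mathbb R^d\}$. Up to a permutation of coordinates, every $d$-dimensional subspace of $\mathbb R^{d+k}$ has this form.
- **(Window)** A bounded set $W\subset\mathbb R^k$ with non-empty interior.

The *cut-and-project set* $X(\alpha,W)$ is the orthogonal projection onto $E_\alpha$ of
$$Z(\alpha,W)=\{(n,m)\in\mathbb Z^d\times\mathbb Z^k:\ \alpha n-m\in W\}.$$
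We call $k$ the codimension. Burago and Kleiner [BK2] asked whether such nets are rectifiable, the basic case being the integer points within a fixed distance of a plane in $\mathbb R^3$. Some regularity of the window is understood, because adding countably many points to $W$ can change the net almost at will. What is known depends on the arithmetic of $\alpha$.

**Rational slopes.** If $\alpha$ has rational entries, $X(\alpha,W)$ is a finite union of cosets of a lattice. Unless it is empty, it is a bounded displacement of a lattice, and so it is rectifiable.

**Diophantine slopes.** Let $D(r)$ be the largest relative error made when the number of points of a net in a cube of side $r$ is replaced by its expected value. The net is rectifiable if
$$\sum_jD(2^j)<\infty, \tag{1.1}$$
see [BK2] for $d=2$ and [ACG] in general. Burago and Kleiner verified (1.1) for planes in $\mathbb R^3$ under a Diophantine condition. Haynes, Kelly and Weiss [HKW] proved rectifiability for almost every $\alpha$, in all dimensions, for every open window whose boundary has Minkowski dimension less than $k$.

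**Irrational slopes in general.** We call $\alpha$ *totally irrational* if $\alpha\mathbb Z^d$ is dense in $\mathbb T^k$. For $k=1$ this just means that $\alpha$ is not rational. Special parallelotope windows give bounded displacements of lattices for all such slopes [DO], while other windows need not [HKW]. To the best of our knowledge, rectifiability has remained open in both directions. No non-rectifiable example was known with a window from the class of [HKW], and the case of an arbitrary plane in $\mathbb R^3$ was undecided.

The obstacle is that averages of a periodic function over an irrational subspace can converge arbitrarily slowly. Aleksanyan [A] made this the basis of a method for proving lower bounds in periodic homogenization. His subspace is a very fast limit of rational ones, so that each approximant leaves a resonance which survives over an enormous range of scales [A, Lemma 3.3]. The data are a lacunary series of very small terms, one for each resonance, with suitably chosen signs [A, Lemma 4.3]. We carry this method over to nets, with the window in the role of the data.

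We use the following notation.

| | |
|---|---|
| $\mathbb T^k$ | the torus $\mathbb R^k/\mathbb Z^k$ |
| $Q$ | the cube $[0,1]^d$ |
| $\Vert x\Vert$ | the distance from $x\in\mathbb R^d$ to $\mathbb Z^d$ in the maximum norm |
| $\Phi_\#\sigma$ | the image of the measure $\sigma\,dx$ under $\Phi$, identified with its density |

A map is *$L$-bi-Lipschitz* if it changes distances by a factor between $1/L$ and $L$. The letter $C$ denotes constants which may change from line to line.

### 1.1. Main results

Our first result shows that the theorem of [HKW] does not extend to all slopes, even for infinitely smooth windows.

**Theorem 1.1.** *Let $d\ge2$ and $k\ge2$. There exist a domain $W\subset\mathbb R^k$ with $C^\infty$ boundary, whose closure is diffeomorphic to a closed ball, and a dense $G_\delta$ set $\mathcal G$ of totally irrational slopes, with the following property. For every $\alpha\in\mathcal G$ and every $y\in\mathbb R^k$, the separated net $X(\alpha,W+y)$ is not rectifiable.*

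The smallest case is a plane in $\mathbb R^4$ with a window bounded by a smooth Jordan curve. By [HKW], the same window gives rectifiable nets for almost every $\alpha$. The proof also shows that $W$ can be taken arbitrarily $C^\infty$-close to a convex domain.

In codimension one, a window with smooth boundary is a finite union of intervals. Here the conclusion is reversed.

**Theorem 1.2.** *Let $k=1$ and let $W$ be a finite union of bounded intervals with non-empty interior. Then for every slope $\alpha$ the set $X(\alpha,W)$ is rectifiable, unless it is empty. The latter can happen only for rational $\alpha$.*

In particular, the integer points within a fixed distance of any irrational plane in $\mathbb R^3$ form a set bi-Lipschitz equivalent to $\mathbb Z^2$.

Both proofs examine one resonance at a time. Near a rational slope the net splits into cosets of a lattice, and the image of each coset in $\mathbb T^k$ drifts very slowly. If $k\ge2$, one coset can drift *along* $\partial W$. A tiny change of the window then prints any pattern we like on that coset.

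If $k=1$, a coset can only drift *across* $\partial W$. This produces a small jump of the density along a hyperplane. The sum (1.1) counts that jump once for every dyadic scale on which it is visible, whereas we remove it with a single map.

## 2. Preliminaries on nets and Jacobians

We will repeatedly use an elementary fact. A bijection $\beta$ between uniformly separated sets is bi-Lipschitz as soon as
$$C^{-1}|z-z'|-C\le|\beta(z)-\beta(z')|\le C|z-z'|+C. \tag{2.1}$$

Let $\alpha$ be totally irrational. Then $E_\alpha^\perp$ contains no non-zero integer vector, so the projection $Z(\alpha,W)\to X(\alpha,W)$ is a bijection. It moves points by a bounded amount. Only finitely many differences of points of $Z(\alpha,W)$ project into the unit ball, so $X(\alpha,W)$ is uniformly separated. By (2.1), the sets $X(\alpha,W)$ and $Z(\alpha,W)$ are bi-Lipschitz equivalent.

Next, put
$$Y(\alpha,W)=\{n\in\mathbb Z^d:\ \alpha n\in W+\mathbb Z^k\}.$$
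Finitely many of the sets $W-\alpha n$ cover $\mathbb T^k$, so $Y(\alpha,W)$ meets every ball of some fixed radius. Hence $X(\alpha,W)$ is a separated net.

The map $(n,m)\mapsto n$ satisfies (2.1) on $Z(\alpha,W)$. If $W$ lies in an open cube of side $1$, this map is also injective. In that case $X(\alpha,W)$ is bi-Lipschitz equivalent to $Y(\alpha,W)$.

The following is the one deep result that we quote. For $d=2$ it is [BK1, Theorem 1.2], after multiplying by a constant; see also [M]. In all dimensions it follows from [DKK], where the Jacobians of bi-Lipschitz maps are shown to form a $\sigma$-porous subset of $C(Q)$.

**Theorem 2.1.** *Let $d\ge2$ and $0<a<b$. There is a continuous $\rho:Q\to[a,b]$ such that no bi-Lipschitz map $\Phi:Q\to\mathbb R^d$ satisfies $|\det\nabla\Phi|=\rho$ almost everywhere.*

We call such a function *non-realizable*.

**Definition 2.2.** Let $T\in\mathbb N$. A set $P\subset\mathbb Z^d\cap TQ$ is an *$L$-forbidden patch of size $T$* if no $Y\subset\mathbb Z^d$ with $Y\cap TQ=P$ admits an $L$-bi-Lipschitz bijection onto $\mathbb Z^d$.

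The next two lemmas pass between densities and nets. They are versions of arguments in [BK1] and [M], and we prove them in the Appendix.

**Lemma 2.3.** *Let $\rho$ be positive, continuous and non-realizable. Let $P_T\subset\mathbb Z^d\cap TQ$ satisfy*
$$T^{-d}\sum_{n\in P_T}\delta_{n/T}\longrightarrow\rho\,dx\quad\text{weakly on }Q\text{ as }T\to\infty. \tag{2.2}$$
*Then for each $L$, the patch $P_T$ is $L$-forbidden for all large $T$.*

**Lemma 2.4.** *Let $\phi\in C_c^\infty(\mathbb R^d)$ be non-negative with integral $1$, and put*
$$\rho(x)=\sum_{(n,m)\in Z(\alpha,W)}\phi(x-n). \tag{2.3}$$
*If $\Psi_\#\rho$ is a positive constant for some bi-Lipschitz homeomorphism $\Psi$ of $\mathbb R^d$, then $Z(\alpha,W)$ is bi-Lipschitz equivalent to $\mathbb Z^d$.*

## 3. Non-rectifiable nets with smooth windows

In this section we prove Theorem 1.1. Windows will be described as sets $\{g>0\}$, with $g\in C^\infty(\mathbb T^k)$ real-valued.

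Let $\mathcal F_0$ be the set of those $g$ which vanish on some non-degenerate straight segment. Let $\mathcal F$ be its closure in $C^\infty(\mathbb T^k)$. Then $\mathcal F$ is separable and completely metrizable.

For $L\in\mathbb N$, let $\mathcal U_L$ be the set of pairs $(\alpha,g)\in\mathbb R^{k\times d}\times\mathcal F$ for which there exist $\theta\in\mathbb T^k$ and $T\in\mathbb N$ such that

- $g(\theta+\alpha n)\ne0$ for every $n\in\mathbb Z^d\cap TQ$;
- $\{n\in\mathbb Z^d\cap TQ:\ g(\theta+\alpha n)>0\}$ is an $L$-forbidden patch of size $T$.

**Proposition 3.1.** *For each $L$, the set $\mathcal U_L$ is open and dense in $\mathbb R^{k\times d}\times\mathcal F$.*

**Proof.** The definition involves finitely many strict inequalities, so $\mathcal U_L$ is open. For density, it suffices to approximate a pair $(\alpha,g)$ with $\alpha$ rational and $g\in\mathcal F_0$. Let $g$ vanish on
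$$I=\{\theta+se:\ |s|\le s_0\},\qquad |e|=1.$$

**Step 1. Isolating one coset.** The group $H=\alpha\mathbb Z^d\subset\mathbb T^k$ is finite, say of order $N$. The kernel $\Lambda$ of the map $\mathbb Z^d\to H$ is a sublattice of index $N$.

For each $\eta\in H\setminus\{0\}$ with $g(\theta+\eta)=0$, add to $g$ a small smooth bump at $\theta+\eta$ whose support avoids the other points of $\theta+H$. These changes can be arbitrarily small in $C^\infty$. We keep the name $g$ for the result. After decreasing $s_0$, the map $s\mapsto\theta+se$ is injective on $[-s_0,s_0]$, and
$$g=0\ \text{ on } I,\qquad g\ne0\ \text{ everywhere on } I+\eta\ \text{ for all }\eta\in H\setminus\{0\}. \tag{3.1}$$
Put
$$Y_0=\{n\in\mathbb Z^d\setminus\Lambda:\ g(\theta+\alpha n)>0\}.$$
This is a union of $b$ cosets of $\Lambda$, for some $b\ge0$.

**Step 2. Choice of the patch.** By Theorem 2.1 there is a continuous non-realizable function
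$$\rho:Q\to\Big[\frac{b+1/2}{N},\ \frac{b+1}{N}\Big].$$
Then $N\rho-b$ takes values in $[1/2,1]$.

Divide $TQ$ into $\lfloor\sqrt T\rfloor^d$ equal cubes. In the cube with centre $c$, select a fraction of the points of $\Lambda$ which equals $N\rho(c/T)-b$ up to rounding. Let $S_T$ be the set of all selected points. Each coset of $\Lambda$ has density $1/N$, so the sets
$$P_T=(Y_0\cap TQ)\cup S_T$$
satisfy (2.2). By Lemma 2.3 we can fix $T$ so that $P_T$ is $L$-forbidden.

**Step 3. Tilting the slope.** Take $t\in\mathbb R^d$ with rationally independent coordinates, so small that $|t\cdot n|\le s_0/2$ for $n\in TQ$. We are free to make $t$ as small as we please. Define $\alpha'$ by
$$\alpha'x=\alpha x+(t\cdot x)e,$$
and write $\theta_n=\theta+\alpha'n$ for $n\in\mathbb Z^d\cap TQ$.

If $n\notin\Lambda$, then $\theta_n$ lies on the segment $I+\alpha n$. By (3.1), $g(\theta_n)\neq0$, and $g(\theta_n)>0$ exactly when $n\in Y_0$.

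If $n\in\Lambda$, then $\theta_n=\theta+(t\cdot n)e$ lies in the middle half of $I$, so $g(\theta_n)=0$. These points are pairwise distinct, because $n\mapsto t\cdot n$ is injective on $\mathbb Z^d$. They also differ from the points $\theta_n$ with $n\notin\Lambda$, where $g$ does not vanish.

**Step 4. Choice of signs.** For each $n\in\Lambda\cap TQ$ take $\psi_n\in C^\infty(\mathbb T^k)$ with $\psi_n(\theta_n)=1$. We choose its support to avoid all other points $\theta_{n'}$, and also the segment $\{\theta+se:\ 3s_0/4\le s\le s_0\}$. Put
$$g'=g+\varepsilon\sum_{n\in\Lambda\cap TQ}\epsilon_n\psi_n,\qquad \epsilon_n=\begin{cases}+1,&n\in S_T,\\-1,&n\notin S_T,\end{cases}$$
where $\varepsilon>0$.

The function $g'$ still vanishes on a segment, so $g'\in\mathcal F_0$. It vanishes at none of the points $\theta_n$, and $g'(\theta_n)>0$ exactly when $n\in P_T$. Thus $(\alpha',g')\in\mathcal U_L$. The sum is finite, so $g'\to g$ in $C^\infty$ as $\varepsilon\to0$. This proves density. ∎

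**Proof of Theorem 1.1.** Since $k\ge2$, there is a convex domain $W_0$ with smooth boundary and closure in $(0,1)^k$, such that $\partial W_0$ contains a segment. Choose $g_0\in C^\infty(\mathbb T^k)$ positive on $W_0$, negative off $\overline{W_0}$, and with $\nabla g_0\ne0$ on $\partial W_0$. Then $g_0\in\mathcal F_0$.

By Proposition 3.1 and Baire's theorem, $\bigcap_L\mathcal U_L$ is a dense $G_\delta$ subset of $\mathbb R^{k\times d}\times\mathcal F$. By the Kuratowski–Ulam theorem, there are functions $g\in\mathcal F$ arbitrarily close to $g_0$ for which
$$\{\alpha:\ (\alpha,g)\in\mathcal U_L\text{ for all }L\}$$
is a dense $G_\delta$ set. Fix such a $g$, and let $\mathcal G$ consist of the totally irrational slopes in this set. Totally irrational slopes form a dense $G_\delta$ set, so $\mathcal G$ is one too.

Zero is a regular value of $g_0$. So if $g$ is close enough to $g_0$, the set $W=\{g>0\}\subset(0,1)^k$ is the image of $W_0$ under a diffeomorphism close to the identity.

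Let $\alpha\in\mathcal G$, $y\in\mathbb R^k$ and
$$Y=Y(\alpha,W+y)=\{n:\ g(\alpha n-y)>0\}.$$
Given $L$, take $\theta$ and $T$ from the definition of $\mathcal U_L$. Since $\alpha\mathbb Z^d$ is dense, there is $n_0$ with $\alpha n_0-y$ so close to $\theta$ that $g(\alpha n_0-y+\alpha n)$ and $g(\theta+\alpha n)$ have the same sign for all $n\in\mathbb Z^d\cap TQ$. Then $(Y-n_0)\cap TQ$ is $L$-forbidden.

Hence $Y$ has no $L$-bi-Lipschitz bijection onto $\mathbb Z^d$. As $L$ is arbitrary, $Y$ is not rectifiable. By Section 2, neither is $X(\alpha,W+y)$. ∎

**Remark 3.2.** The Baire argument is a compact form of the inductive construction in [A]. At each stage the slope is fixed so accurately that later stages cannot disturb the patches already printed. The function $g$ is a series of very small bumps with chosen signs.

## 4. Codimension one

We now prove Theorem 1.2. Rational slopes were treated in the Introduction, so we regard $\alpha$ as a vector in $\mathbb R^d\setminus\mathbb Q^d$.

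Write $W$ as a disjoint union of intervals, and put $f(s)=\sum_{m\in\mathbb Z}\mathbf 1_W(s-m)$. This function is $1$-periodic, with mean $\bar f=|W|>0$. Let $\mu$ be the $1$-periodic measure obtained by placing a unit mass at every integer translate of every endpoint of these intervals. Then
$$|f(s)-f(s')|\le\mu([s,s'])\qquad\text{for } s\le s'. \tag{4.1}$$

Take $\phi$ as in Lemma 2.4, supported in $[-R,R]^d$ and positive on a sufficiently large ball. The density (2.3) is
$$\rho(x)=\sum_{n\in\mathbb Z^d}f(\alpha\cdot n)\,\phi(x-n).$$
It is smooth with bounded gradient. Since $Y(\alpha,W)$ meets all large balls, $\rho\ge a$ for some $a>0$. In this section constants may depend on $d$, $W$ and $\phi$.

**Proposition 4.1.** *There is a bi-Lipschitz homeomorphism $\Psi$ of $\mathbb R^d$ with $\Psi_\#\rho=\bar f$.*

As in [BK2], the map $\Psi$ will be an infinite composition. The difference is that some of its factors act on a whole range of scales at once.

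### 4.1. Preliminary results

For $r>0$ and $1\le i\le d$, put
$$A_{i,r}\sigma(x)=\frac1r\int_0^r\sigma(x+te_i)\,dt,\qquad [\sigma]_{i,r}=\sup_x\int_0^r|\nabla\sigma(x+te_i)|\,dt.$$
We call $[\sigma]_{i,r}$ the *cost* of applying $A_{i,r}$ to $\sigma$. The product $M_r=A_{1,r}\cdots A_{d,r}$ is the average over $x+[0,r]^d$.

All these averages commute, and they preserve constants and lower bounds. None of them increases the supremum of a function, the supremum of its gradient, or any cost.

The partial derivative $\partial_iM_rh(x)$ equals $1/r$ times the difference between the means of $h$ over two opposite faces of the cube $x+[0,r]^d$. Therefore, for any constant $c$,
$$|\nabla M_rh(x)|\le\frac{2\sqrt d}{r}\sup_{x+[0,r]^d}|h-c|. \tag{4.2}$$

The first lemma uses monotone rearrangement along parallel lines, as in [K]. Its bound does not involve the length $r$.

**Lemma 4.2.** *Let $\sigma\ge a$ be smooth, with $[\sigma]_{i,r}\le\varepsilon$. Then there is a $(1+2\varepsilon/a)$-bi-Lipschitz diffeomorphism $\Phi$ of $\mathbb R^d$ with $\Phi_\#\sigma=A_{i,r}\sigma$.*

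**Proof.** Take $i=d$, and write $A=A_{d,r}$ and $x=(x',t)$. Let $G(x',t)=\int_0^t\sigma(x',s)\,ds$. For fixed $x'$, both $G$ and $AG$ are increasing diffeomorphisms of $\mathbb R$. Define the smooth function $\tau=\tau(x',t)$ by
$$AG(x',\tau)=G(x',t),$$
and put $\Phi(x',t)=(x',\tau)$. Since $G(x',\tau)\le AG(x',\tau)\le G(x',\tau+r)$, we have $t\in[\tau,\tau+r]$.

Differentiating the defining equation gives
$$A\sigma(x',\tau)\,\partial_t\tau=\sigma(x',t),\qquad A\sigma(x',\tau)\,\nabla_{x'}\tau=\frac1r\int_0^r\!\!\int_{\tau+s}^{t}\nabla_{x'}\sigma(x',u)\,du\,ds.$$
The first identity says that $\Phi_\#\sigma=A\sigma$. All values of the last variable that occur here lie in $[\tau,\tau+r]$. So the right side of the second identity has length at most $\varepsilon$, and also $|\sigma(x',t)-A\sigma(x',\tau)|\le\varepsilon$.

Thus $\nabla\Phi=I+e_d\otimes w$ with $|w|\le2\varepsilon/A\sigma(x',\tau)\le 2\varepsilon/a$. The inverse matrix is $I-e_d\otimes w/\partial_t\tau$, and
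$$|w|/\partial_t\tau\le2\varepsilon/\sigma(x',t)\le2\varepsilon/a.\qquad∎$$

**Lemma 4.3.** *There are integers $1=q_1<q_2<\cdots$ such that, with $\delta_j=\|q_j\alpha\|$,*
$$0<\delta_j\le2^{-j},\qquad q_{j+1}\le(3/\delta_j)^d,\qquad q_{j+2}\ge2q_j.$$
*Moreover, if $p\in\mathbb Z^d$ and $|q_j\alpha-p|_\infty=\delta_j$, then $\gcd(p_1,\dots,p_d,q_j)=1$.*

**Proof.** Let $q_{j+1}$ be the least positive integer with $\|q_{j+1}\alpha\|\le\delta_j/2$. Dirichlet's theorem gives the upper bound for it. We have $\delta_j>0$ because $\alpha\notin\mathbb Q^d$.

By minimality, $\|q\alpha\|>\delta_j$ for $1\le q<q_j$. This gives $q_{j+1}>q_j$ and the statement about the common divisor. Finally, $\|(q_{j+2}-q_{j+1})\alpha\|\le\frac34\delta_j$, so $q_{j+2}-q_{j+1}>q_j$. ∎

### 4.2. Removing one resonance

The next lemma is an estimate of Denjoy–Koksma type. It says that an average of length $1/\delta$ removes the resonance with denominator $q$ at a cost $C/q$, however small $\delta$ may be.

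**Lemma 4.4.** *Let $q\in\mathbb N$ and $p\in\mathbb Z^d$ satisfy $\gcd(p_1,\dots,p_d,q)=1$. Put $\zeta=q\alpha-p$ and $\delta=|\zeta|_\infty$. Choose $i$ with $|\zeta_i|=\delta$, and let $B=A_{i,1/\delta}$. Then*
$$[M_q^2\rho]_{i,1/\delta}\le C/q, \tag{4.3}$$
$$\sup|BM_q^2\rho-\bar f|\le C\delta,\qquad \sup|\nabla BM_q^2\rho|\le C\delta/q, \tag{4.4}$$
*where $C$ does not depend on $p$ or $q$.*

**Proof.** We have
$$M_q\rho(y)=\sum_nf(\alpha\cdot n)K(y-n),\qquad K=M_q\phi\ge0.$$
The translates of $[0,q]^d$ by $q\mathbb Z^d$ tile $\mathbb R^d$. So the weights $K(y-n)$ add up to $q^{-d}$ on each coset of $q\mathbb Z^d$. The homomorphism $n\mapsto p\cdot n$ from $(\mathbb Z/q\mathbb Z)^d$ to $\mathbb Z/q\mathbb Z$ is onto. Hence
$$\sum_{n:\ p\cdot n\equiv l\ (\mathrm{mod}\ q)}K(y-n)=\frac1q,\qquad l=0,\dots,q-1. \tag{4.5}$$

Fix $x$, put $s=\zeta\cdot x/q$, and let $y\in x+[0,q]^d$. If $K(y-n)\ne0$, then $|n-x|_\infty\le(R+2)q$. If also $p\cdot n\equiv l \pmod q$, then
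$$\alpha\cdot n\equiv\frac lq+s+\frac{\zeta\cdot(n-x)}q\pmod1.$$
The last term is at most $C_0\delta$ in absolute value, where $C_0=d(R+2)$. By (4.1) and (4.5),
$$|M_q\rho(y)-F(s)|\le\Theta(s)\qquad\text{for all }y\in x+[0,q]^d,$$
where
$$F(s)=\frac1q\sum_{l=0}^{q-1}f\Big(s+\frac lq\Big),\qquad \Theta(s)=\frac1q\sum_{l=0}^{q-1}\mu\Big(s+\frac lq+[-C_0\delta,C_0\delta]\Big).$$
Averaging in $y$ and using (4.2), we obtain
$$|M_q^2\rho(x)-F(s)|\le\Theta(s),\qquad |\nabla M_q^2\rho(x)|\le\frac{2\sqrt d}{q}\,\Theta(s). \tag{4.6}$$

The functions $F$ and $\Theta$ have period $1/q$. Their means are $\bar f$ and $2C_0\delta\,\mu([0,1))$ respectively. When $x$ moves a distance $1/\delta$ in the direction $e_i$, the variable $s$ runs at constant speed through exactly one period. Averaging (4.6) along this segment gives
$$|BM_q^2\rho-\bar f|\le C\delta,\qquad B\big(|\nabla M_q^2\rho|\big)\le C\delta/q.$$
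These inequalities imply (4.4). Multiplying the second one by $1/\delta$ gives (4.3). ∎

**Proof of Proposition 4.1.** We apply to $\rho$ an infinite sequence of averages with finite total cost, and then compose the corresponding maps.

**Step 1. The sequence of averages.** Take $q_j$ and $\delta_j$ from Lemma 4.3. Let $B_j$ be the operator of Lemma 4.4 for $q=q_j$ and a nearest integer vector $p$ to $q_j\alpha$.

We begin by applying $M_1^2$. This has finite cost because $\nabla\rho$ is bounded. We then proceed in rounds. At the start of round $j$, the averages already applied include $M_{q_j}^2$.

Let $N_j\ge0$ be the integer with $2^{N_j}q_j<q_{j+1}\le2^{N_j+1}q_j$. Round $j$ consists of the following operators, in this order:
$$B_j;\qquad M_{2q_j},\ M_{4q_j},\ \dots,\ M_{2^{N_j}q_j};\qquad M_{q_{j+1}},\ M_{q_{j+1}}.$$
The middle list is empty if $N_j=0$. Each $M_r$ is applied as $d$ successive one-dimensional averages.

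**Step 2. The total cost.** By (4.3), the operator $B_j$ costs at most $C/q_j$.

Consider a later average $A_{i,r}$ in round $j$, and let $\sigma$ be the function to which it is applied. We claim that
$$\sup|\nabla\sigma|\le C\delta_j/r.$$
If $r\le2q_j$, this follows from the second bound in (4.4). If $r>2q_j$, then some $M_{r'}$ with $r'\ge r/2$ has already been applied after $B_j$. The claim then follows from (4.2) and the first bound in (4.4).

Each of these averages therefore costs at most $C\delta_j$. By Lemma 4.3, their number is $d(N_j+2)\le C\log(1/\delta_j)$. So the total cost of all rounds is at most
$$C\sum_{j\ge1}\Big(\frac1{q_j}+\delta_j\log\frac1{\delta_j}\Big).$$
This sum is finite, because $q_{j+2}\ge2q_j$ and $\delta_j\le2^{-j}$.

**Step 3. Passage to the limit.** Let $\sigma_l$ be the result of the first $l$ one-dimensional averages. Then $\sigma_l\ge a$, and $\sigma_l\to\bar f$ uniformly by (4.4).

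Compose the first $l$ maps given by Lemma 4.2, and follow them by a translation so that the origin is fixed. This gives homeomorphisms $\Psi_l$ such that $(\Psi_l)_\#\rho$ is a translate of $\sigma_l$. By Step 2 they are all $L$-bi-Lipschitz, for a single $L$.

Along a subsequence, $\Psi_l$ and $\Psi_l^{-1}$ converge locally uniformly to a bi-Lipschitz homeomorphism $\Psi$ and its inverse. For $h\in C_c(\mathbb R^d)$,
$$\int h(\Psi)\,\rho\,dx=\lim_l\int h(\Psi_l)\,\rho\,dx=\bar f\int h\,dx.$$
Hence $\Psi_\#\rho=\bar f$. ∎

**Proof of Theorem 1.2.** By Proposition 4.1 and Lemma 2.4, $Z(\alpha,W)$ is bi-Lipschitz equivalent to $\mathbb Z^d$. By Section 2, so is $X(\alpha,W)$. ∎

### 4.3. Concluding comments

Theorems 1.1 and 1.2 decide, in each codimension, whether all smooth windows give rectifiable nets for all irrational slopes. They do not decide the same question for convex or polytopal windows when $k\ge2$. The construction of Section 3 needs a boundary which a line can cross many times. The argument of Section 4 uses the fact that a finite subgroup of the circle is evenly spread, whereas a finite subgroup of $\mathbb T^k$ may lie in a proper subtorus. We expect polytopal windows to give rectifiable nets for every slope, but we have not proved this.

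## Appendix

**Proof of Lemma 2.3.** Suppose the conclusion fails for some $L$. Then along a sequence $T\to\infty$ there are sets $Y_T\subset\mathbb Z^d$ with $Y_T\cap TQ=P_T$, and $L$-bi-Lipschitz bijections $\beta_T:Y_T\to\mathbb Z^d$. We may assume that $\beta_T$ vanishes at some point of $P_T$.

By Kirszbraun's theorem, the map $n/T\mapsto\beta_T(n)/T$, defined for $n\in P_T$, extends to an $L$-Lipschitz map $\Phi_T$ on $Q$. A subsequence converges uniformly to a map $\Phi$. Since $\rho>0$, the sets $P_T/T$ converge to $Q$ in the Hausdorff metric. Hence $\Phi$ is $L$-bi-Lipschitz. By invariance of domain, $U=\Phi(\operatorname{int}Q)$ is open.

Let $h\in C_c(U)$, and let $m\in\mathbb Z^d$ satisfy $m/T\in\operatorname{supp}h$. Then $m/T=\Phi(x)$ with $x$ in a fixed compact subset of $\operatorname{int}Q$. Choose $n\in P_T$ with $|n/T-x|=o(1)$. Then $|\beta_T(n)-m|=o(T)$, and therefore $|\beta_T^{-1}(m)/T-x|=o(1)$, uniformly in $m$.

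For large $T$ it follows that $\beta_T^{-1}(m)\in P_T$ for all such $m$. Consequently
$$T^{-d}\sum_{m\in\mathbb Z^d}h(m/T)=T^{-d}\sum_{n\in P_T}h\big(\Phi_T(n/T)\big).$$
Letting $T\to\infty$ gives $\int h=\int_Qh(\Phi)\rho$. By the area formula, $\int h=\int_Qh(\Phi)|\det\nabla\Phi|$ as well. Since $h$ is arbitrary, $|\det\nabla\Phi|=\rho$ almost everywhere. This contradicts the choice of $\rho$. ∎

**Proof of Lemma 2.4.** After a dilation of $\Psi$ we may assume that $\Psi_\#\rho=1$. For $z=(n,m)\in Z(\alpha,W)$, let $\nu_z=\Psi_\#\phi(\cdot-n)$. These are probability measures whose sum is Lebesgue measure. So the numbers
$$a_{z,l}=\nu_z\big(l+[0,1)^d\big),\qquad z\in Z(\alpha,W),\ l\in\mathbb Z^d,$$
have all row sums and all column sums equal to $1$.

Join $z$ to $l$ when $a_{z,l}>0$. This forces $|l-\Psi(n)|\le C$, so the resulting bipartite graph is locally finite. A finite set of vertices on either side has total weight equal to its cardinality, so it has at least that many neighbours.

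Hall's theorem for locally finite graphs, together with the Schröder–Bernstein argument, gives a bijection $\beta:Z(\alpha,W)\to\mathbb Z^d$ with $|\beta(n,m)-\Psi(n)|\le C$. It satisfies (2.1), and hence is bi-Lipschitz. ∎
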